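\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}

\title[Conic bundles and weak approximation]{Conic bundles and weak approximation in characteristic two}
\author{Claude}
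\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that over any global field of characteristic $2$, a smooth conic bundle surface with a rational point satisfies weak approximation at all places of good reduction, and at all places if it has a model with smooth discriminant. Neither the number of singular fibers nor the finite field of constants is restricted. More generally, for $p$-primary Severi--Brauer bundles over $\bP^n$ in characteristic $p$ that are semistable in codimension one, each $R$-equivalence class of rational points is dense in the product of the corresponding local classes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{section_intro}

The subject of this paper is the distribution of rational points on conic bundles. Sarkisov \cite{Sarkisov} showed how to bring such a bundle into a standard form, and Oesinghaus \cite{Oesinghaus} extended this to perfect fields of characteristic different from $2$, assuming resolution of singularities. Over a nonclosed field, the main question about these models is where their rational points lie. For surfaces over a global field, a conjecture going back to Colliot-Th\'el\`ene and Sansuc predicts that rational points are dense in the Brauer--Manin set. In particular, a single rational point should force weak approximation outside a finite set of places; see \cite[\S 5]{Boughattas} for the field $\bF_q(t)$.

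Over number fields the conjecture follows from Schinzel's hypothesis \cite{CTSansuc,CTSD}. Unconditional results require that the singular fibers be few \cite{CTSSD} or have residue fields of very small degree \cite{BMS,AchenjangWoo}, or else they are statistical \cite{FreiSofos}. Over function fields of curves, weak approximation at places of good reduction is known for separably rationally connected varieties when the constant field is algebraically closed \cite{HassettTschinkel}. Hu \cite{Hu} proved it when the constant field is an infinite algebraic extension of a finite field, given a rational point and a smooth projective model. These arguments need points on moduli spaces of curves, which a fixed finite field does not supply.

Let $K$ be any global field of characteristic $2$, for instance $\bF_2(t)$. Let $V\to\bP^1_K$ be a smooth projective conic bundle surface with $V(K)\neq\emptyset$. We prove that
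\begin{itemize}
\item the closure of $V(K)$ in $\prod_v V(K_v)$ is open, and is a union of products of local $R$-equivalence classes,
\item $V$ satisfies weak approximation at all places of good reduction, and
\item $V$ satisfies weak approximation at all places if it extends to a conic bundle over a geometrically ruled surface with smooth discriminant curve.
\end{itemize}
We know of no result in the literature that gives approximation at almost all places, over a fixed global field, for all conic bundle surfaces with a rational point. Theorem \ref{thm_main} proves the first two statements more generally, for bundles over $\bP^n$ whose fibers are Severi--Brauer varieties of $p$-power index, over any global field of characteristic $p$.

The proof produces rational curves in the base over which the bundle acquires a section. This is the classical approach to unirationality, carried out by Yanchevski\u{\i} \cite{Yanchevskii} and Koll\'ar \cite{KollarLocal} over local fields, and by Mestre \cite{Mestre} and Koll\'ar--Mella \cite{KollarMella} when there are few singular fibers. We first approximate Koll\'ar's local curves by a global curve in the base, along which the ramification is trivial at the chosen places. We then remove the ramification globally by an Artin--Schreier cover of genus zero that has prescribed local points. These covers are torsors under twisted forms of a unipotent group that Kaplan, Scanlon and Wagner \cite{KSW} used in model theory; see also \cite{Hempel}.

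This falls short of the full conjecture. We do not prove the Hasse principle, we do not determine which classes at the remaining bad places contain rational points, and we obtain nothing for conic bundles in odd characteristic.

\section{Preliminaries}\label{section_prelim}

In this section $k$ is a field of characteristic $p>0$. Varieties are geometrically integral, $y$ is the coordinate on $\bA^1\subset\bP^1$, and $\wp(w)=w^p-w$. Over a complete discretely valued field, smooth morphisms are open on rational points, and the rational points of a proper closed subset of a smooth variety are nowhere dense. We use these facts without comment, as well as weak approximation for smooth rational varieties. Our reference for Brauer groups is \cite{CTSk}.

\subsection{Conic bundles and Severi--Brauer bundles}

\begin{definition}\label{def_admissible}
Let $V$ be a smooth projective $k$-variety and let $n\geq1$. A flat morphism $\pi\colon V\to\bP^n_k$ is \emph{admissible} if there are a reduced, possibly empty, hypersurface $\Delta\subset\bP^n_k$ and a dense open subset $\Delta^\circ\subset\Delta$, smooth over $k$, with the following properties.
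\begin{itemize}
\item Over $U=\bP^n\setminus\Delta$, the morphism $\pi$ is a Severi--Brauer scheme of positive relative dimension, whose class $\alpha\in\Br(U)$ is killed by a power $p^m$ of $p$.
\item At every point above $\Delta^\circ$, the $\bP^n$-scheme $V$ is \'etale locally a hypersurface $u_1\cdots u_r=\delta$ in $\bA^N\times\bP^n$, where $1\leq r\leq N$ and $\delta$ is a local equation of $\Delta$.
\end{itemize}
\end{definition}

The main example has $p=2$. By a \emph{conic bundle} we mean a flat family of plane conics with smooth generic fiber. Locally it is defined by a form
\[
a_0u_0^2+a_1u_1^2+a_2u_2^2+b_0u_1u_2+b_1u_0u_2+b_2u_0u_1,
\]
and its \emph{discriminant} is the zero scheme of
\begin{equation}\label{eq_disc}
a_0b_0^2+a_1b_1^2+a_2b_2^2+b_0b_1b_2.
\end{equation}
A geometric fiber is a double line exactly when all $b_i$ vanish. Near a pair of distinct lines the form is \'etale locally $u_1u_2-\delta u_0^2$, and the total space is smooth at the node exactly when $\delta=0$ is a smooth divisor. Hence a conic bundle over $\bP^n_k$ with smooth total space is admissible if double lines occur only in codimension at least $2$.

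For $n=1$ this last condition is automatic: a fiber $2L$ on a smooth surface would have $L^2=0$ and $K_V\cdot L=-1$, contradicting adjunction. For arbitrary $p$, further examples come from Artin's models \cite{Artin} of Severi--Brauer varieties over curves.

For the rest of this subsection, $\pi$ is admissible. If $L/k$ is a field extension, we call $g\colon\bP^1_L\to\bP^n_L$ \emph{transversal} when the scheme
\[
Z_g:=\bA^1_L\cap g^{-1}(\Delta)
\]
is finite \'etale over $L$ and maps into $\Delta^\circ$. No condition is imposed at $\infty$. Whenever the image of $g$ meets $U$, we regard $g^*\alpha$ as an element of $\Br(L(y))$.

\begin{lemma}\label{lemma_residue}
After shrinking $\Delta^\circ$, there is a $\bZ/p^m$-torsor $\widetilde\Delta\to\Delta^\circ$ with the following property. Let $g\colon\bP^1_L\to\bP^n_L$ be transversal, and suppose that $g^*\alpha$ vanishes over $L((1/y))$. Then $g^*\alpha=0$ if and only if the pullback of $\widetilde\Delta$ to $Z_g$ is trivial.
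\end{lemma}

\begin{proof}
Let $A$ be the henselized local ring of $\bP^n$ at a generic point of $\Delta$. The fiber of $\pi$ over this point is generically smooth, so $\alpha$ is split by an unramified extension of the fraction field of $A$. By Witt's theorem \cite[\S\S 1.4, 3.6]{CTSk}, we can write
\[
\alpha=\beta+(\chi,\delta),\qquad \beta\in\Br(A),\quad \chi\in H^1(A,\bZ/p^m).
\]
These data and this identity spread out to an \'etale morphism $S\to\bP^n$ that is an isomorphism over a dense open subset of the given component of $\Delta$. Do this for each component, shrink $\Delta^\circ$ accordingly, and let $\widetilde\Delta$ be the torsor given by the restrictions of the classes $\chi$.

At a point of $Z_g$, the morphism from the spectrum of the henselized local ring to $\bP^n$ lifts to $S$, and $g^*\delta$ is a uniformizer. Thus $g^*\alpha$ is unramified at this point if and only if $g^*\chi$ vanishes there. This proves necessity. Conversely, if the torsor is trivial over $Z_g$, then $g^*\alpha$ is unramified everywhere, so it belongs to $\Br(\bP^1_L)=\Br(L)$. It is zero because $\Br(L)$ injects into $\Br(L((1/y)))$.
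\end{proof}

From now on $\Delta^\circ$ is as in Lemma \ref{lemma_residue}. An \emph{arc} through $x\in V(k)$ is a point of $V(k[[s]])$ that specializes to $x$.

\begin{lemma}\label{lemma_arcs}
\leavevmode
\begin{enumerate}[\rm(a)]
\item For each $x\in V(k)$ there are $\gamma\in\bP^n(k[[s]])$ and $N\geq1$ such that every arc congruent to $\gamma$ modulo $s^N$ has its generic point in $U$ and lifts to an arc through $x$.
\item Let $g\colon\bP^1_k\to\bP^n_k$ meet $U$, with $g^*\alpha=0$. Let $y_0,y_1\in\bP^1(k)$ be distinct, and suppose that the formal germ of $g$ at $y_i$ lifts to an arc through $x_i\in V(k)$. Then $g$ lifts to a morphism $f\colon\bP^1_k\to V$ with $f(y_i)=x_i$ for $i=0,1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The arcs through a point $x$ form an open subset of $V(k((s)))$, which is nonempty because $V$ is smooth. It therefore contains a point above $U$. There $\pi$ is smooth, hence open, which gives (a).

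In (b), the generic fiber of the pullback of $V$ is a projective space over $k(y)$. Weak approximation at the places $y_0$ and $y_1$ gives a $k(y)$-point specializing to $x_0$ and $x_1$, and it extends to $\bP^1$ by properness.
\end{proof}

Note that the lifting hypothesis in (b) holds automatically when $\pi(x_i)=g(y_i)\in U$.

\begin{lemma}\label{lemma_src}
The variety $V$ is separably rationally connected.
\end{lemma}

\begin{proof}
We may assume $k$ algebraically closed. Let $\ell$ be a line that meets $\Delta$ transversally and only in $\Delta^\circ$. Then $V_\ell=\pi^{-1}(\ell)$ is smooth by Definition \ref{def_admissible}, and rational by Tsen's theorem. It therefore carries a very free rational curve $f$ through two general points \cite[IV.3]{KollarBook}; in particular $\pi f$ is nonconstant. The normal bundle of $V_\ell$ in $V$ is $\pi^*\cO(1)^{\oplus(n-1)}$, so $f^*T_V$ is ample.
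\end{proof}

\subsection{\texorpdfstring{$R$}{R}-equivalence}

Two rational points of a projective variety are \emph{$R$-equivalent} if they are connected by a chain of morphisms from $\bP^1$, defined over the ground field and joined at rational points. We use the following results of Koll\'ar.

\begin{theorem}\label{thm_kollar}
Let $F$ be a nonarchimedean local field with residue field $\kappa$, and let $X$ be a smooth projective separably rationally connected $F$-variety of dimension at least $2$.
\begin{enumerate}[\rm(a)]
\item The $R$-equivalence classes of $X(F)$ are open and finite in number.
\item If $x,x'\in X(F)$ are $R$-equivalent, there is $f\colon\bP^1_F\to X$ with $f(\infty)=x$, $f(0)=x'$ and $f^*T_X(-2)$ ample.
\item If $X$ has a smooth proper model whose special fiber $X_0$ is separably rationally connected, then specialization gives a bijection $X(F)/R\to X_0(\kappa)/R$.
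\end{enumerate}
\end{theorem}

Part (a) is \cite[Cor.~1.5]{KollarLocal} and part (c) is \cite[Thm.~2]{KollarSpec}. Part (b) is \cite[Thm.~23]{KollarSpec}, applied to the points $(x,\infty)$ and $(x',0)$ of $X\times\bP^1$.

\subsection{Artin--Schreier covers of genus zero}

Let $E$ be an \'etale $k$-algebra of degree $r\geq1$. For $h,b\in E$, put
\[
C(h,b):=\{(y,w)\in\bA^1\times\Res_{E/k}\bA^1 : \wp(w)=hy+b\}.
\]
Over $\bar k$ this curve is given by $r$ equations $\wp(w_i)=h_iy+b_i$, where $h_i$ and $b_i$ are the images of $h$ and $b$ under the homomorphisms $E\to\bar k$. In particular, $y\colon C(h,b)\to\bA^1$ is finite \'etale.

We call $h$ \emph{general} if $h_1,\dots,h_r$ are linearly independent over $\bF_p$. This excludes finitely many hyperplanes over $\bar k$, so it is a nonempty Zariski open condition. The next lemma is a twisted form of \cite[Cor.~2.9]{KSW}, valid over imperfect fields.

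\begin{lemma}\label{lemma_genus0}
Let $h\in E$ be general. For every sufficiently large power $q$ of $p$ and every $b\in E$, the curve $C(h^q,b)$ is isomorphic to $\bA^1$ over $k$.
\end{lemma}

\begin{proof}
The curve $G=C(h,0)$ is a smooth subgroup of a vector group. A nontrivial $\bF_p$-linear combination of the functions $h_iy$ has a simple pole at $\infty$, so it does not belong to $\wp(\bar k(y))$. By Artin--Schreier theory, $G$ is geometrically connected. Being unipotent of dimension one, it becomes isomorphic to $\bG_a$ over the perfect closure of $k$ \cite[Cor.~15.5]{Borel}, hence over $k^{1/q}$ for all large $q$.

Equivalently, the base change of $G$ along the $q$-th power map $k\to k$ is $\bG_a$. Since $E$ is \'etale, the map $e\otimes c\mapsto e^qc$ identifies the same base change of $E$ with $E$. It sends $h\otimes1$ to $h^q$. Thus $C(h^q,0)\cong\bG_a$. Finally, $C(h^q,b)$ is a torsor under this group, and $H^1(k,\bG_a)=0$.
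\end{proof}

\begin{proposition}\label{prop_split}
Let $K$ be a global field of characteristic $p$, let $\Sigma$ be a finite set of places, and let $y_v\in K_v$ for $v\in\Sigma$. Let $Z\subset\bA^1_K$ be a finite \'etale subscheme, and let $\widetilde Z\to Z$ be a $\bZ/p^m$-torsor that becomes trivial over $K_v$ for each $v\in\Sigma$. Then there is a finite \'etale morphism $\varphi\colon\bA^1_K\to\bA^1_K$ such that
\begin{itemize}
\item the pullback of $\widetilde Z$ to $\varphi^{-1}(Z)$ is trivial, and
\item $y_v\in\varphi(K_v)$ for each $v\in\Sigma$.
\end{itemize}
\end{proposition}

\begin{proof}
We may assume $Z\neq\emptyset$ and $m\geq 1$. Suppose first that $m=1$. Write $Z=\Spec E$, let $e\in E$ be the restriction of $y$, and let $\wp(w)=a$ be an equation for $\widetilde Z$. By assumption, $a\in\wp(E\otimes K_v)$ for $v\in\Sigma$. Since $E$ is dense in $\prod_{v\in\Sigma}E\otimes K_v$, we may change $a$ by an element of $\wp(E)$ so that it is topologically nilpotent in each $E\otimes K_v$. Choose a general $h\in E$. After multiplication by an element of $K^\times$, it too is topologically nilpotent in each $E\otimes K_v$.

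For a large power $q$ of $p$, consider the curve
\[
C=C(h^q,a-h^qe),\qquad \wp(w)=h^q(y-e)+a.
\]
By Lemma \ref{lemma_genus0} it is an affine line. Let $\varphi$ be its projection to the $y$-line. Once $q$ is large, $h^q(y_v-e)+a$ is topologically nilpotent, so it lies in $\wp(E\otimes K_v)$ by Hensel's lemma. Hence $y_v\in\varphi(K_v)$.

Write $\varphi^{-1}(Z)=\Spec B$. The structure map $E\to B$ sends $e$ to $y$, and the equation of $C$ holds in $E\otimes_KB$. Multiplication $E\otimes_KB\to B$ kills $y-e$, so it sends $w$ to a solution of $\wp(w)=a$ in $B$. This settles the case $m=1$.

For $m>1$, apply this case to the quotient $\bZ/p$-torsor, and choose preimages in $K_v$ of the $y_v$. The pullback of $\widetilde Z$ is then induced from a $\bZ/p^{m-1}$-torsor. The latter is again trivial over each $K_v$, because $H^1(L,\bZ/p^{m-1})\to H^1(L,\bZ/p^m)$ is injective for any field $L$. We conclude by induction.
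\end{proof}

Such a morphism $\varphi$ is a polynomial, so it extends to $\bP^1$ with $\varphi(\infty)=\infty$. If $g$ is transversal, then so is $g\varphi$, and $Z_{g\varphi}=\varphi^{-1}(Z_g)$.

\section{Proof of the main result}\label{section_proof}

Let $K$ be a global field of characteristic $p$, with completions $K_v$ and valuation rings $\cO_v$. An admissible morphism $\pi\colon V\to\bP^n_K$ has \emph{good reduction} at $v$ if it extends to a morphism $\cV\to\bP^n_{\cO_v}$, with $\cV$ smooth and projective over $\cO_v$, whose special fiber is admissible. The conditions of Definition \ref{def_admissible} spread out, so this holds for all but finitely many $v$.

\begin{theorem}\label{thm_main}
Let $K$ be a global field of characteristic $p$, let $\pi\colon V\to\bP^n_K$ be admissible, and let $x\in V(K)$. Denote the $R$-equivalence classes of $x$ in $V(K)$ and $V(K_v)$ by $[x]$ and $[x]_v$.
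\begin{enumerate}[\rm(i)]
\item The set $[x]$ is dense in $\prod_v[x]_v$.
\item If $\pi$ has good reduction at $v$, then $[x]_v=V(K_v)$.
\item If $p=2$, $n=1$, and $\pi$ extends to a conic bundle over $\bP^1_{\cO_v}$ whose discriminant is a regular scheme, then $[x]_v=V(K_v)$.
\end{enumerate}
In particular, $V$ satisfies weak approximation at the set of all places as in {\rm(ii)} or {\rm(iii)}. The closure of $V(K)$ in $\prod_vV(K_v)$ is the open set
\[
\bigcup_{x'\in V(K)}\ \prod_v\,[x']_v.
\]
\end{theorem}

\begin{corollary}\label{cor_smooth}
Let $C$ be a smooth projective curve over a finite field of characteristic $2$, let $S\to C$ be a $\bP^1$-bundle, and let $\cV\to S$ be a conic bundle with smooth discriminant. Suppose that the generic fiber $V$ of $\cV\to C$ is smooth and has a rational point. Then $V$ satisfies weak approximation at all places of the function field of $C$.
\end{corollary}

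Indeed, (iii) applies at every place.

\begin{remark}
For a concrete case, let $a\in\bF_{2^r}$ have absolute trace $1$. Let $P(t,y)$ define a smooth curve in $\bP^1\times\bP^1$ over $\bF_{2^r}$, of arbitrary bidegree $(2d,2e)$ with $d,e\geq1$, that is separable over the $t$-line. Then the surface
\[
u_1^2+u_1u_2+au_2^2=P(t,y)
\]
over $\bF_{2^r}(t)$ satisfies weak approximation as soon as it has one rational point.
\end{remark}

Before giving the proof, we record two local facts that are needed only for (iii). Let $F$ be a local field of characteristic $2$, with valuation ring $\cO$ and normalized valuation $v$. Let $\pi\colon V\to\bP^1_F$ be a smooth conic bundle surface that extends to a conic bundle over $\bP^1_\cO$ with regular discriminant $\cD$. Assume that $\cD$ does not contain the special fiber.

Then $\cD$ is a disjoint union of spectra of valuation rings of finite extensions of $F$, one for each closed point of $\Delta=\cD_F$. In particular, distinct closed points of $\Delta$ have distinct reductions. There are no double lines, since at such a point \eqref{eq_disc} would lie in the square of the maximal ideal. Therefore the components of the singular fibers form an \'etale double cover of $\cD$.

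Over the henselization of $\bP^1_\cO$ at a point of $\cD$, splitting off a nondegenerate binary form puts the conic in the shape
\begin{equation}\label{eq_local}
u_1^2+u_1u_2+au_2^2=\delta u_0^2,
\end{equation}
where $\delta$ defines $\cD$ and $\wp(w)=a$ defines the double cover. The Brauer class of \eqref{eq_local} is the cyclic algebra attached to this Artin--Schreier extension and to $\delta$. So the double cover restricts to the torsor $\widetilde\Delta$ of Lemma \ref{lemma_residue}, with $m=1$.

For a finite morphism $\rho\colon\bP^1_F\to\bP^1_F$ that is \'etale over $\Delta$, call a closed point of $\rho^{-1}(\Delta)$ \emph{nonsplit} if the pullback of $\widetilde\Delta$ to it is nontrivial. This pullback is then the unramified quadratic extension of its residue field. Taking $\rho$ to be the identity defines the nonsplit points of $\Delta$.

Call $\xi\in U(F)$ \emph{soluble} if its fiber has an $F$-point. The fiber is then a projective line, so it determines a class in $V(F)/R$. We write $\xi\sim\xi'$ if two soluble points determine the same class. By Theorem \ref{thm_kollar}(a), the classes of $\sim$ are open in $U(F)$.

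\begin{lemma}\label{lemma_units}
Let $\rho$ be as above, and let $y_0,y_1\in\bP^1(F)$ have soluble images under $\rho$. Suppose that some coordinate on $\bP^1_F$, with pole $y_0$ and zero $y_1$, takes unit values at all nonsplit points. Then $\rho(y_0)\sim\rho(y_1)$.
\end{lemma}

\begin{proof}
Use this coordinate as $y$. We look for a finite \'etale $\varphi\colon\bA^1\to\bA^1$ that trivializes the torsor over the nonsplit points and has $0\in\varphi(F)$. If there are no nonsplit points, take the identity.

Otherwise let $E$ be the product of their residue fields, and let $e\in\cO_E^\times$ be the value of $y$. The torsor is given by $\wp(w)=a$ for any $a\in\cO_E$ whose reduction has absolute trace $1$ in each factor. Since $e$ is a unit, the elements $h\in\cO_E$ for which $he$ has this property form a nonempty open set. Choose a general one. Take a large power $q$ of $2$ such that the $q$-th power map is the identity on the residue fields of $\cO_E$. We may then take $a=h^qe$. Let $\varphi$ be the projection of $C(h^q,0)\cong\bA^1$ to the $y$-line. It trivializes the torsor as in the proof of Proposition \ref{prop_split}, and the point $(y,w)=(0,0)$ lies above $0$.

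Since $\rho\varphi(\infty)=\rho(y_0)$ is soluble, Lemma \ref{lemma_residue} gives $(\rho\varphi)^*\alpha=0$. Now apply Lemma \ref{lemma_arcs}(b).
\end{proof}

\begin{lemma}\label{lemma_even}
Suppose that a soluble point $\xi$ has the same reduction as a nonsplit point $e\in\Delta$. Then $e$ is $F$-rational. Moreover, a rational point $\xi'\neq e$ with this reduction is soluble if and only if the sections $\xi'$ and $e$ of $\bP^1_\cO$ meet with even multiplicity.
\end{lemma}

\begin{proof}
Evaluate \eqref{eq_local} along a section through the given reduction. The left side becomes the norm form of the unramified quadratic extension of $F$. Hence a point $\xi'\in U(F)$ with this reduction is soluble if and only if $v(\delta(\xi'))$ is even. In particular $v(\delta(\xi))\geq2$.

Let $t$ be a local equation of the section $\xi$, so that $\delta=\delta(\xi)+ct$. As $\cD$ is regular, $\delta$ is not in the square of the maximal ideal, so $c$ is a unit. Thus $\cD$ is \'etale over $\cO$ at a rational point of the special fiber, and $e$ is rational. Finally, $v(\delta(\xi'))$ is the intersection multiplicity of $\xi'$ and $e$.
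\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
By Lemma \ref{lemma_src}, Theorem \ref{thm_kollar} applies to $V$ over each $K_v$. Steps 1--4 prove (i). Fix a nonempty finite set $\Sigma$ of places and nonempty open subsets $W_v\subset[x]_v$ for $v\in\Sigma$. After shrinking, $W_v$ lies above $U$, so that $\pi(W_v)$ is open. We must find a point of $[x]$ that belongs to every $W_v$.

\medskip
\emph{Step 1.} We may suppose that $\pi(x)\in U$.

Take $\gamma=(\gamma_0:\dots:\gamma_n)$ and $N$ from Lemma \ref{lemma_arcs}(a), with $\gamma_i\in K[[s]]$ not all divisible by $s$. Let $A$ be the affine space of tuples $G=(G_0,\dots,G_n)$ of polynomials in $y$ of degree at most $N+1$ such that
\[
s^{N+1}G_i(1/s)\equiv\gamma_i \pmod{s^N}.
\]
The constant and linear coefficients are unconstrained, so the morphism
\[
A\times\bA^1\to\bA^{n+1}\times\bA^{n+1},\qquad (G,y)\mapsto(G(y),G'(y)),
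\]
is smooth. Consider the pairs $(\xi,\eta)$ such that $\xi=0$, or $[\xi]\in\Delta\setminus\Delta^\circ$, or $[\xi]\in\Delta^\circ$ and $\eta$ is tangent at $\xi$ to the cone over $\Delta$. They form a set of codimension at least $2$. Its preimage therefore does not dominate $A$. As $K$ is infinite, some $G\in A(K)$ defines a transversal morphism $g$. By construction, the germ of $g$ at $\infty$ lifts to an arc through $x$.

Apply Proposition \ref{prop_split}, with the empty set of places, to the pullback of $\widetilde\Delta$ to $Z_g$. The germ of $g\varphi$ at $\infty$ still lifts to an arc through $x$, so $(g\varphi)^*\alpha$ vanishes over $K((1/y))$. By Lemma \ref{lemma_residue} it is zero. In particular, the fiber of $\pi$ above $g\varphi(y_1)$ has a rational point for any $y_1\in K$ with $g\varphi(y_1)\in U$. This point is $R$-equivalent to $x$ by Lemma \ref{lemma_arcs}(b), and we replace $x$ by it.

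\medskip
\emph{Step 2.} There are $d\geq1$ and morphisms $f_v\colon\bP^1_{K_v}\to V_{K_v}$, for $v\in\Sigma$, such that $f_v(\infty)=x$, $f_v(0)\in W_v$, and $\pi f_v$ is transversal of degree $d$.

Theorem \ref{thm_kollar}(b) provides $f_v$ with the required values at $\infty$ and $0$ and with $f_v^*T_V(-2)$ ample. The map $\pi f_v$ is nonconstant: otherwise $d\pi$, which is surjective at $x$, would give a nonzero map from $f_v^*T_V$ to a trivial bundle. Composing with suitable powers of $y$, we make all the degrees equal to one integer $d$.

Let $M$ be the $K_v$-scheme of morphisms $f$ with $f(\infty)=x$, $\deg(\pi f)=d$, and $f^*T_V(-2)$ ample. For these, $H^1(\bP^1,f^*T_V(-3))=0$. Hence $M$ is smooth, and so is the evaluation of $1$-jets
\[
M\times\bA^1\to TV,\qquad (f,y)\mapsto(f(y),f'(y)),
\]
where $TV$ is the total space of the tangent bundle.

The map $\pi f$ is transversal provided these jets avoid three subsets of $TV$:
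\begin{itemize}
\item the vectors at points above $\Delta\setminus\Delta^\circ$,
\item the vectors at points above $\Delta^\circ$ where $\pi$ is not smooth, and
\item the vectors at the other points above $\Delta^\circ$ whose image under $d\pi$ is tangent to $\Delta$.
\end{itemize}
All three have codimension at least $2$. For the first this follows from flatness, for the second from the local equations in Definition \ref{def_admissible}, and the third is a family of hyperplanes over a divisor. So $\pi f$ is transversal for $f$ in a dense open subset of $M$. This subset has $K_v$-points arbitrarily close to $f_v$, and we replace $f_v$ by one of them.

\medskip
\emph{Step 3.} There is a transversal morphism $g\colon\bP^1_K\to\bP^n_K$ with $g(\infty)=\pi(x)$ such that, for each $v\in\Sigma$, we have $g(0)\in\pi(W_v)$ and the pullback of $\widetilde\Delta$ to $Z_g\otimes K_v$ is trivial.

Fix homogeneous coordinates of $\pi(x)$. A morphism of degree $d$ sending $\infty$ to $\pi(x)$ is given by a unique tuple of polynomials of degree at most $d$ having these coordinates as coefficients of $y^d$. Thus the transversal ones form an open subset $Q$ of an affine space over $K$.

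Since $\pi(x)\notin\Delta$, the schemes $Z_g$ are the fibers of a finite \'etale morphism $\mathcal Z\to Q$. Let $\widetilde{\mathcal Z}\to\mathcal Z$ be the pullback of $\widetilde\Delta$. The Weil restriction $\Res_{\mathcal Z/Q}\widetilde{\mathcal Z}$ is \'etale over $Q$. The image of its $K_v$-points, which is the set of $g\in Q(K_v)$ for which the torsor is trivial, is therefore open.

This open set contains $\pi f_v$ by Lemma \ref{lemma_residue}, because the lift $f_v$ shows that $(\pi f_v)^*\alpha=0$. The condition $g(0)\in\pi(W_v)$ is also open and is satisfied by $\pi f_v$. Weak approximation on $Q$ now gives $g$.

\medskip
\emph{Step 4.} Statement (i) holds.

Apply Proposition \ref{prop_split} to the torsor on $Z_g$, with $y_v=0$ for all $v\in\Sigma$, and put $g_1=g\varphi$. Then $g_1$ is transversal, and the torsor on $Z_{g_1}$ is trivial. Moreover $g_1(\infty)=\pi(x)\in U$, so the germ of $g_1$ at $\infty$ lifts to $V$. By Lemma \ref{lemma_residue}, $g_1^*\alpha=0$.

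Let $Y$ be the pullback of $V$ to the open subset $g_1^{-1}(U)\subset\bP^1_K$. It is a smooth variety whose generic fiber is a projective space over $K(y)$. So $Y$ is $K$-rational and satisfies weak approximation. The preimage of $W_v$ in $Y(K_v)$ is open, and it is nonempty because $0\in\varphi(K_v)$ and $g(0)\in\pi(W_v)$. Hence there is a point of $Y(K)$, not above $\infty$, whose image in $V$ lies in every $W_v$. By Lemma \ref{lemma_arcs}(b), this image belongs to $[x]$.

\medskip
\emph{Step 5.} Statement (ii) holds.

Let $V_0\to\bP^n_\kappa$ be the reduction, an admissible morphism over a finite field, and let $\alpha_0$ be its Brauer class. By Lemma \ref{lemma_src} and Theorem \ref{thm_kollar}(c), it suffices to show that any two points $x_0,x_1\in V_0(\kappa)$ are $R$-equivalent. By Lemma \ref{lemma_arcs}(a) and weak approximation for $\bP^n$ over $\kappa(y)$, there is a morphism $g\colon\bP^1_\kappa\to\bP^n_\kappa$, not contained in the discriminant, whose germs at $0$ and $\infty$ lift to arcs through $x_0$ and $x_1$.

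Let $q$ be a power of $p$ that kills $\alpha_0$, and compose $g$ with $y\mapsto y^q$. Since $\kappa$ is perfect, this replaces $L=\kappa(y)$ by $L^{1/q}$. Under the Frobenius isomorphism $L^{1/q}\cong L$, restriction of Brauer classes is multiplication by $q$. Thus $\alpha_0$ pulls back to zero, and Lemma \ref{lemma_arcs}(b) joins $x_0$ to $x_1$.

\medskip
\emph{Step 6.} Statement (iii) holds.

Put $F=K_v$. If $\cD$ contains the special fiber, then by regularity it has no other component. In that case $\Delta$ is empty, and $\alpha\in\Br(\bP^1_F)=\Br(F)$ vanishes because $V(F)\neq\emptyset$. Lemma \ref{lemma_arcs}(b) gives the result.

Otherwise we are in the setting of Lemmas \ref{lemma_units} and \ref{lemma_even}. Every $R$-equivalence class is open, so it contains points above $U$. It therefore suffices to prove $\xi_0\sim\xi_1$ for distinct soluble points $\xi_0,\xi_1$. If $\xi_i$ has the same reduction as a nonsplit point, denote that point by $e_i$; it is rational by Lemma \ref{lemma_even}. If not, put $e_i=\xi_i$. We choose a coordinate $t$ on $\bP^1_F$ and integers $n_0,n_1$ as follows.

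\begin{enumerate}[\rm(A)]
\item Suppose $e_0\neq e_1$. Let $L_i$ be a primitive linear form over $\cO$ vanishing at $e_i$, and put $t=L_1/L_0$. Then $t$ is a unit at every nonsplit point other than $e_0,e_1$. If $e_i$ is nonsplit, then $e_0$ and $e_1$ have distinct reductions, and Lemma \ref{lemma_even} allows us to define $n_i$ by $v(t(\xi_i))=2n_i$. In this case $n_1>0$ if $i=1$, and $n_0<0$ if $i=0$. If instead $e_i=\xi_i$, take $n_i$ with the same sign convention, and so large in absolute value that every point with $v(t)=2n_i$ is soluble and equivalent to $\xi_i$.
\item Suppose $e_0=e_1$, so that this point is nonsplit. Let $t$ be a coordinate on $\bP^1_\cO$ vanishing at it. Then $|t|\geq1$ at all other nonsplit points, allowing the value $\infty$, and $v(t(\xi_i))=2n_i$ with $n_i>0$.
\end{enumerate}

In both cases,
\begin{equation}\label{eq_circle}
\text{every $\xi\in\bP^1(F)$ with $v(t(\xi))=2n_i$ is soluble, and $\xi\sim\xi_i$.}
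\end{equation}
This needs proof only when $e_i$ is nonsplit and $\xi\neq\xi_i$. The points $\xi$ and $\xi_i$ then meet $e_i$ with the same even multiplicity, so $\xi$ is soluble by Lemma \ref{lemma_even}. The ratio of primitive linear forms vanishing at $\xi$ and $\xi_i$ is a unit at $e_i$ for the same reason. It is a unit at the other nonsplit points because their reductions are different. Lemma \ref{lemma_units}, with $\rho$ the identity, proves \eqref{eq_circle}.

Multiply $t$ by a unit so that the point $t=1$ is not in $\Delta$. Choose $a\in\cO$ whose reduction has absolute trace $1$, and $\varepsilon\in F^\times$ with $v(\varepsilon)>\max(|n_0|,|n_1|)$. Define $\rho\colon\bP^1_F\to\bP^1_F$ by
\[
t=\frac{y^2+\varepsilon y+a\varepsilon^2}{1+\varepsilon y+a\varepsilon^2y^2}.
\]
This map has degree $2$, and the numerator of its derivative is $\varepsilon(1+a\varepsilon^2)(1+y)^2$. Its only branch point is thus $t=1$, so it is \'etale over $\Delta$. The fibers over $t=0$ and $t=\infty$ are given by the unramified quadratic extension of $F$, so they contain no nonsplit point.

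Over $\bar F$, the inequality $|y|<1$ implies $|t|<1$, and $|y|>1$ implies $|t|>1$. The nonsplit points of $\rho^{-1}(\Delta)$ therefore satisfy $|y|=1$ in case (A), and $|y|\geq1$ in case (B).

Choose distinct $y_0,y_1\in F$ with $v(y_i)=n_i$. Then $v(t(\rho(y_i)))=2n_i$, so $\rho(y_i)\sim\xi_i$ by \eqref{eq_circle}. At every nonsplit point, the coordinate $(y-y_1)/(y-y_0)$ has absolute value $|y_0|^{-1}$ in case (A), and $1$ in case (B). After rescaling it, Lemma \ref{lemma_units} gives $\rho(y_0)\sim\rho(y_1)$. Hence $\xi_0\sim\xi_1$.

\medskip
It remains to describe the closure of $V(K)$. By (ii) and Theorem \ref{thm_kollar}(a), the products of local $R$-equivalence classes partition $\prod_vV(K_v)$ into finitely many open and closed sets. By (i), rational points are dense in each of these sets that contains one.
\end{proof}

\begin{remark}
Theorem \ref{thm_main} reduces the determination of the closure of $V(K)$ to that of the image of $V(K)$ in the finite set $\prod_vV(K_v)/R$. Every point constructed above is $R$-equivalent to the initial one, so determining this image in general requires a different source of rational points.
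\end{remark}

\end{document}
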